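\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\bCP}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\nd}{\nabla}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\nn}[1]{(\ref{#1})}

\begin{document}

\begin{abstract}
We prove that the connected sum of any number of copies of $S^2\times S^2$
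carries an Einstein metric of positive scalar curvature, and that so does
$(2k-1)\CP\#(k-1)\bCP$ for every $k\geq1$. Thus neither the second Betti
number nor the signature of a positive Einstein four-manifold is bounded.
Applications include collapsing sequences of such manifolds, examples with
every finite cyclic fundamental group, and the classification up to
homeomorphism of the simply connected spin four-manifolds that admit positive
scalar curvature together with positive $Q$-curvature. The metrics come from
Einstein metrics with a cone singularity along a torus. These are constructed
for all cone angles in $(0,2\pi]$ by a continuity method.
\end{abstract}

\title{Einstein metrics on connected sums, $Q$-curvature, and cone
deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The GJMS operators \cite{GJMS} and Branson's $Q$-curvatures \cite{Br} carry
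global information through their signs. Gover and Peterson \cite{GP} made these
objects explicit by means of tractor calculus, and the study of positivity was
one of the uses they had in view. In dimension four that study is tied to
topology. Suppose that a closed four-manifold has a metric of positive scalar
curvature and positive total $Q$-curvature. Then the Paneitz operator is
non-negative and annihilates only constants \cite{Gu}, and the conformal class
contains a metric of positive Ricci curvature \cite{CGY}. It is natural to ask
which manifolds carry such metrics, and whether there are infinitely many of
them; see \cite{Lai} for recent work on this class. The basic examples are the
Einstein metrics of positive scalar curvature, which we call positive Einstein
metrics. They are critical for the total $Q$-curvature, and on them the GJMS
operators factor into Laplace type operators \cite{Go}.

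In dimension four the supply of these examples has been very small. To our
knowledge the only simply connected closed manifolds previously known to carry
one are $S^4$, $S^2\times S^2$ and $\CP\# j\bCP$ with $0\leq j\leq8$. Apart from
the round sphere, the known metrics are K\"ahler \cite{Siu,TY,Ti} or conformally
K\"ahler \cite{Pa,CLW}. See \cite{Be,Le} for surveys. By contrast, Sasakian
geometry gives positive Einstein manifolds with arbitrarily large second Betti
number in dimensions five and seven \cite{BG}. In dimension four Sha and Yang
\cite{SY} and Anderson \cite{An} found metrics of positive Ricci curvature with
arbitrarily large second Betti number, but these are not Einstein.

The main purpose of this paper is to show that the manifolds
\[
\#m\,(S^2\times S^2)\quad(m\geq0)\qquad\mbox{and}\qquad
(2k-1)\CP\#(k-1)\bCP\quad(k\geq1)
\]
all carry positive Einstein metrics. This is Theorem~\ref{main}. No largeness
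assumption is made on $m$ or $k$. The volumes tend to zero in both families, and
free quotients give positive Einstein rational homology spheres with any finite
cyclic fundamental group (Corollary~\ref{quot}). For simply connected spin
four-manifolds it follows that, up to homeomorphism, the signature is the only
obstruction to having both scalar curvature and $Q$-curvature positive
(Corollary~\ref{Qcor}).

The two families are the cyclic branched covers of $S^4$ and $\CP$ along the
Clifford torus. The double covers are K\"ahler--Einstein surfaces. We start from
these and decrease the cone angle along the torus from $2\pi$ towards zero. The
idea of looking for special metrics on cyclic branched covers is due to Gromov
and Thurston \cite{GT}, and Fine and Premoselli \cite{FP} used it to construct
negatively curved Einstein metrics. Deformation of a cone angle is familiar from
hyperbolic geometry \cite{HK} and K\"ahler geometry \cite{Do}. Einstein metrics
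with cone singularities along a surface were studied in \cite{AL}. We also use
the classical reduction of the Einstein equations with two commuting Killing
fields to a harmonic map problem; see \cite{We}, and \cite{LS} for Ricci-flat
Riemannian applications. The periodic arrangement of axes was suggested by the
Ricci-flat metrics of Myers and Korotkin--Nicolai, in the form given in
\cite{KRWY}.

There are two main new points. The first is that the linearised problem is
invertible at every solution. Symmetry fixes the conformal structure of the orbit
space, and then the Lichnerowicz eigenvalue bound is exactly what is needed to
exclude a kernel. This is shown in Section~\ref{deform}. The second is that the
volume cannot collapse while the angle stays positive. This follows from a
variation formula and an estimate in conformal coordinates on the orbit space.
It is proved in Section~\ref{closing}, along with the resulting compactness
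theorem. Section~\ref{setting} describes the setting and derives the
applications.

\section{Einstein metrics and torus actions}\label{setting}

We write $\Delta=\nd^a\nd_a$ and normalise Einstein metrics by $\Ric=3g$. Let
$\T=\R^2/2\pi\Z^2$. Fix $N\in\{4,6\}$ and put
\[
R=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\ \ (N=4),\qquad
R=\begin{pmatrix}1&-1\\1&0\end{pmatrix}\ \ (N=6),\qquad
V_j=R^j\begin{pmatrix}1\\0\end{pmatrix}.
\]
Then $R^{N/2}=-1$, and $V_{j-1},V_j$ is a basis of $\Z^2$ for every $j$.

Let $\Sigma$ be the closed unit disc, with centre $o$ and coordinate
$\zeta=e^{-(x+iz)}$. Thus $\Sigma\setminus\{o\}$ is the half-cylinder $x\geq0$,
$z\in\R/2\pi\Z$. Mark the vertices $p_j=(0,2\pi j/N)$, and let $I_j$ be the edge
from $p_j$ to $p_{j+1}$. Form $M$ from $\Sigma\times\T$ by collapsing the circle
generated by $V_j$ over $I_j$, and the whole torus over each vertex. We write $Z$
for the torus over $o$ and $\cA$ for the cycle of $N$ two-spheres over
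$\partial\Sigma$.

The {\em corner chart} at $p_j$ is given by
\[
z-2\pi j/N+ix=\tfrac12(r_2+ir_1)^2,\qquad r_1,r_2\geq0,\quad
|z-2\pi j/N|<2\pi/N .
\]
In it we use angles $\theta^1,\theta^2$ with $\partial/\partial\theta^1=V_j$ and
$\partial/\partial\theta^2=V_{j-1}$. These charts cover $\partial\Sigma$, and the
pairs $(r_1e^{i\theta^1},r_2e^{i\theta^2})$ define the smooth structure of $M$
near $\cA$. A function is called {\em even} of a given regularity if, in each
corner chart, its extension by reflection in both axes has that regularity.

We consider metrics
\begin{equation}\label{ansatz}
g=h+G_{ab}\,d\theta^ad\theta^b ,
\end{equation}
where $G$ is a positive definite matrix function on the interior of $\Sigma$ and
$h$ is conformal to $|d\zeta|^2$. In any conformal coordinates we write $h$ as
$e^{2\nu}$ times the Euclidean metric. Such a metric is {\em symmetric} if it is
invariant under
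\[
\cR:(x,z,\theta)\mapsto(x,z+2\pi/N,R\theta).
\]
In that case $h$ and $G$ have period $\pi$ in $z$.

Put $\rho=\sqrt{\det G}$, $f=\log\rho$ and $\Phi=G/\rho$. Then $\Phi$ takes values
in the hyperbolic plane of positive unimodular matrices, with metric
$\gamma=\frac12\tr(\Phi^{-1}d\Phi)^2$. On this plane $R$ acts as a rotation
through $\pi$ or $\pm2\pi/3$ about a point $\Phi_o$. On functions from $\Sigma$
the Laplacian of $g$ is $\Delta=\Delta_h+\nd f\cdot\nd$. The volume measure of $g$
projects to $4\pi^2d\mu$, where $d\mu=\rho\,dA_h$, and we put
$\cV=\int_\Sigma d\mu$.

The Ricci tensor of \nn{ansatz} has no mixed components. Its vertical and
horizontal parts are
\[
-\tfrac12(\Delta G-\nd G\cdot G^{-1}\nd G)\qquad\mbox{and}\qquad
Kh-\nd^2f-\tfrac12df^2-\tfrac12\Phi^*\gamma ,
\]
where $K$ is the Gauss curvature of $h$. Let $E=\Ric-3g$. Its vertical part
$E_\T$ satisfies $-2E_\T=(\Delta f+6)G+\rho\,\tau(\Phi)$, where $\tau$ is the
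tension field with respect to $g$. So $E_\T=0$ is equivalent to
\begin{equation}\label{vert}
\Delta f=-6\quad(\mbox{that is, }\Delta_h\rho=-6\rho),\qquad \tau(\Phi)=0 .
\end{equation}
When these hold, $E=\rho^{-1}\Theta+e\,h$, where
\begin{equation}\label{hor}
e=K+\tfrac14|\nd f|^2-\tfrac14|d\Phi|^2,\qquad
\Theta=-\rho\,(\nd^2f+\tfrac12df^2+\tfrac12\Phi^*\gamma)^\circ ,
\end{equation}
and $\circ$ denotes the trace-free part on $\Sigma$.

In a corner chart we write
\begin{equation}\label{corner}
G=e^{s+v}r_1^2(d\theta^1+r_2^2\omega\,d\theta^2)^2+e^{s-v}r_2^2(d\theta^2)^2 .
\end{equation}
Then $f=\log(r_1r_2)+s$ and $\Phi^*\gamma=dU^2+\alpha^2$, where
\[
U=\log(r_1/r_2)+v,\qquad
\alpha=e^Ud(r_2^2\omega)=e^vr_1(2\omega\,dr_2+r_2\,d\omega).
\]
Suppose that $s,v,\omega,\nu$ are smooth and even. Let $\kappa$ be the function on
the edges whose value on $I_j$ is the length of the gradient of
$G(V_j,V_j)^{1/2}$. Thus
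\begin{equation}\label{kappa}
2\log\kappa=s+v-2\nu\ \mbox{ on }r_1=0,\qquad
2\log\kappa=s-v-2\nu\ \mbox{ on }r_2=0 .
\end{equation}
Smooth even functions are smooth functions of $r_1^2$ and $r_2^2$, and the forms
$r_a^2d\theta^a$ are smooth on $M$. Hence $g$ extends smoothly over $\cA$ exactly
when $\kappa\equiv1$.

For $N=4$ the manifold $M$ is $S^2\times S^2$, and we let $g_1$ be the product
Einstein metric. For $N=6$ it is the toric blow-up of $\CP$ at three points. This
surface has a K\"ahler--Einstein metric $g_1$ \cite{Siu,TY}. By uniqueness up to
automorphisms \cite{BM}, we may take $g_1$ invariant under $\T$ and the symmetry
group of the hexagon.

In both cases $g_1$ is a toric K\"ahler metric, so the orthogonal complements of
the orbits are integrable and $\theta\mapsto-\theta$ is an isometry. The fixed
surface of this isometry consists of four copies of the orbit space, which is a
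right-angled geodesic polygon. Map the polygon conformally onto $\Sigma$, sending
its centre to $o$. By symmetry we may assume that its vertices go to the $p_j$,
and by Schwarz reflection the corner charts are smooth isothermal coordinates on
the fixed surface. So $g_1$ is a symmetric metric of the form \nn{ansatz},
\nn{corner}, with $s,v,\omega,\nu$ smooth and even.

Sections~\ref{deform} and \ref{closing} are devoted to the following result.

\begin{theorem}\label{cone}
Let $N=4$ or $6$ and $0<\beta<1$. There is a symmetric metric $g_\beta$ of the
form \nn{ansatz} which is smooth on $M\setminus Z$, satisfies $\Ric=3g_\beta$
there, and has cone angle $2\pi\beta$ along $Z$. More precisely, for large $x$ we
have $h=e^{2n-2\beta x}(dx^2+dz^2)$, where
\begin{equation}\label{asym}
n=n(o)+O(e^{-2\beta x}),\qquad G=G(o)+O(e^{-2\beta x})
\end{equation}
together with all derivatives in $x$ and $z$, and $G(o)$ is positive definite.
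\end{theorem}

\subsection{Branched covers}

Smooth metrics are obtained by changing the period of $z$.

\begin{theorem}\label{main}
For every $k\geq1$ the manifolds
\[
\#(k-1)(S^2\times S^2)\qquad\mbox{and}\qquad(2k-1)\CP\#(k-1)\bCP
\]
carry smooth $\T$-invariant Einstein metrics of positive scalar curvature.
\end{theorem}

\begin{proof}
For $k=1$ these are $S^4$ and $\CP$. For $k=2$ they carry the metrics $g_1$, up to
orientation. Let $k\geq3$ and $\beta=2/k$. Since $V_{j+N/2}=-V_j$, we may repeat
the construction of $M$ with $z\in\R/k\pi\Z$. This gives a closed manifold $M_k$
whose orbit space is a disc with $kN/2$ edges and central coordinate
$\zeta'=e^{-\beta(x+iz)}$.

The data of $g_\beta$ have period $\pi$, so they define an Einstein metric on
$M_k$ away from the central torus. There $h=\beta^{-2}e^{2n}|d\zeta'|^2$, and by
\nn{asym} both $n$ and $G$ have bounded second derivatives in $\zeta'$. The
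equations $E_\T=0$ and $e=0$ form a semilinear elliptic system for $(G,n)$.
Hence $G$ and $n$ are smooth at $\zeta'=0$, and the metric is smooth on $M_k$.

The fundamental group of $M_k$ is generated by loops in $\T$, and these are
killed over the edges. A closed simply connected four-manifold with an effective
$\T$-action is a connected sum of copies of $S^2\times S^2$, $\CP$ and $\bCP$
\cite{OR}. Our manifold has $kN/2$ fixed points, so $b_2=kN/2-2$. Its invariant
spheres generate $H_2$, and the sum of their self-intersection numbers is
$p_1$, which is three times the signature. These numbers are the same as in $M$.
For $N=4$ they are all zero, so the intersection form is even and
$M_k=\#(k-1)(S^2\times S^2)$. For $N=6$ they are all $-1$, so the form is odd, of
rank $3k-2$ and signature $-k$. Reverse the orientation and use
$\CP\#(S^2\times S^2)\cong2\CP\#\bCP$ to obtain the second manifold.
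\end{proof}

\begin{corollary}\label{quot}
(i) In both families the volume tends to zero as $k\to\infty$.\\
(ii) Every finite cyclic group is the fundamental group of a closed oriented
positive Einstein four-manifold with the rational homology of $S^4$.
\end{corollary}

\begin{proof}
The diameters are at most $\pi$. Closed four-manifolds with bounded Ricci
curvature, bounded diameter and a lower volume bound have finitely many
diffeomorphism types \cite[Theorem 1.12]{CN}. This gives (i).

For (ii) take $N=4$ and $k\geq2$. The isometry
$(z,\theta)\mapsto(z+\pi,\theta+2\pi V_0/k)$ of $M_k$ preserves orientation and
has order $k$. Its non-trivial powers move every orbit other than the central
one, and they act on that by non-trivial translations. So the action is free.
The quotient has fundamental group $\Z_k$ and Euler characteristic $2$.
\end{proof}

\subsection{Branson's $Q$-curvature}

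In the notation of \cite{GP}, the $Q$-curvature in dimension four is
$Q_4=-2{\sf P}_{ab}{\sf P}^{ab}+2{\sf J}^2-\Delta{\sf J}$. If $\Ric=3g$ then
${\sf P}=g/2$ and ${\sf J}=2$. So the metrics of Theorem~\ref{main} have $Q_4=6$,
and their Paneitz operator $P_4=\Delta(\Delta-2)$ is non-negative. In particular
there are infinitely many simply connected four-manifolds, spin and non-spin, on
which the scalar curvature and $Q_4$ can both be positive. In the spin case we
obtain a complete answer up to homeomorphism.

\begin{corollary}\label{Qcor}
For a closed simply connected smooth spin four-manifold the following are
equivalent.\\
(i) Its signature is zero.\\
(ii) It is homeomorphic to a positive Einstein manifold.\\
(iii) It is homeomorphic to a Riemannian manifold with positive scalar curvature
and positive $Q$-curvature.
\end{corollary}

\begin{proof}
An even unimodular form of signature zero is a sum of hyperbolic planes. So (i)
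implies that the manifold is homeomorphic to some $\#m(S^2\times S^2)$ \cite{Fr},
and Theorem~\ref{main} gives (ii). We have just seen that (ii) implies (iii).
Finally (iii) implies (i) by Lichnerowicz's vanishing theorem for the
$\hat A$-genus.
\end{proof}

\section{The deformation problem}\label{deform}

Fix $\beta_0\in(0,\frac12)$ and a H\"older exponent $a\in(0,1)$, and put
$\delta=\beta_0$. We consider angles $\beta\geq\beta_0$.

Let $\cX^0$ be the space of functions on $\Sigma\setminus\{o\}$ which are even of
class $C^{0,a}$ and lie in $e^{-\delta x}C^{0,a}$ on the cylinder $x\geq1$. Define
$\cX^2$ in the same way with $C^{2,a}$, but allow the addition of a constant.
Define spaces $\cY^0,\cY^2$ of symmetric matrix functions by the same conditions
on $x\geq1$, and by requiring in each corner chart that
\[
G_{11}/r_1^2,\qquad G_{12}/(r_1r_2)^2,\qquad G_{22}/r_2^2
\]
be even of the stated regularity. These requirements agree on overlaps, because
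$V_{j+1}+V_{j-1}$ is a multiple of $V_j$. Call $G\in\cY^2$ {\em admissible} if it
is positive definite in the interior, including at $o$, and has the form
\nn{corner} with $s,v,\omega$ even of class $C^{2,a}$. This is an open condition.
Unless stated otherwise we work in the subspaces fixed by $\cR$.

Choose a symmetric conformal metric $h_*$ which is smooth and even in the corner
charts and equals $dx^2+dz^2$ for $x\geq1$. Choose a smooth function $\hat x$ of
$x$ which vanishes near $0$ and equals $x$ for $x\geq1$. We write
\[
h=b\,h_*,\qquad b=e^{2n-2\beta\hat x},\qquad n\in\cX^2 .
\]
A {\em solution with angle $\beta$} is a symmetric pair $(G,n)$, with $G$
admissible, for which $g$ is a smooth Einstein metric on $M\setminus Z$. The
metric $g_1$ is a solution with angle $1$.

Let $\chi(x)\geq0$ be a non-zero smooth function with compact support in $x>1$,
and let $m_0$ be the midpoint of $I_0$. Set
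\[
\cF_\beta(G,n,\lambda)=\big(bE_\T,\ b\,e+\lambda\chi,\ \kappa(m_0)-1\big)
\in\cY^0\times\cX^0\times\R ,
\]
with $e$ given by \nn{hor}. The real unknown $\lambda$ compensates for a relation
imposed by the Bianchi identity.

To see that $\cF_\beta$ has the stated target, work in a corner chart and put
\[
D_i=r_i^{-1}\partial_i,\qquad
\Delta_{(m)}=\partial_1^2+\partial_2^2+m(D_1+D_2).
\]
With Euclidean gradients and norms, the equations $E_\T=0$ and $e=0$ become
\begin{equation}\label{system}
\begin{aligned}
\Delta_{(2)}s&=-|\nd s|^2-6e^{2\nu},\\
\Delta_{(1)}v+(D_1-D_2)s&=|\alpha|^2-\nd s\cdot\nd v,\\
\Delta_{(3)}\omega+2\omega D_2(s+2v)&=-\nd(s+2v)\cdot\nd\omega,\\
\Delta_{(0)}\nu-\tfrac12(D_1+D_2)s+\tfrac12(D_1-D_2)v
&=\tfrac14(|\nd s|^2-|\nd v|^2-|\alpha|^2).
\end{aligned}
\end{equation}
The differences of the two sides in the first three lines are the components of
$-2e^{2\nu}E_\T$ in the frame $\partial_sG,\partial_vG,\partial_\omega G$. In the
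last line the difference is $-e^{2\nu}e$.

For even $u$ we have $D_1u=\int_0^1(\partial_1^2u)(tr_1,r_2)\,dt$, so $D_i$ maps
even $C^{j,a}$ functions to even $C^{j-2,a}$ functions. Moreover $\Delta_{(m)}$ is
the Euclidean Laplacian on $\R^{m+1}\times\R^{m+1}$, acting on the lifts
$u(|y_1|,|y_2|)$. Lifting preserves $C^{j,a}$. This is elementary for $j\leq1$
and then follows by induction from elliptic regularity. So the usual Schauder
theory holds for $\Delta_{(m)}$ on even functions.

On $x\geq1$ the first two components of $\cF_\beta$ are constant multiples of
$\Delta_0G$ and $\Delta_0n$, where $\Delta_0=\partial_x^2+\partial_z^2$, plus
terms that are quadratic in $\nd G$, carry a factor $e^{-2\beta x}$, or have
compact support. It follows that $\cF_\beta$ is a smooth map and depends smoothly
on $\beta$.

\begin{lemma}\label{zeros}
(i) If $\cF_\beta(G,n,\lambda)=0$, then $\lambda=0$ and $(G,n)$ is a solution with
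angle $\beta$.\\
(ii) At a solution, any element $(\dot G,\dot n,\dot\lambda)$ of the kernel of
$D\cF_\beta$ is smooth and has $\dot\lambda=0$ and $\dot\kappa\equiv0$.
\end{lemma}

\begin{proof}
The system \nn{system} is triangular in its second order terms, among which we
count the $D_i$. So a solution of class $C^{j,a}$ gains a derivative in $s$, then
in $v$, and then in $\omega$ and $\nu$. Thus these functions are smooth and even.
The same applies to the linearised system.

Since $E_\T=0$, the identity $\dv E=\frac12d\tr E$ reads
$\dv_h\Theta=-e\,d\rho$. In the coordinates $(x,z)$ this says
\begin{equation}\label{bianchi}
\partial_i\Theta_{ij}=\lambda\chi\,\partial_j\rho .
\end{equation}
Also $\Theta\to0$ as $x\to\infty$. In a corner chart let $A=r_1e^{(s+v)/2}$ and
$B=r_2e^{(s-v)/2}$. Then
\[
\Theta=-(B\nd^2A+A\nd^2B+\tfrac12AB\alpha^2)^\circ .
\]
This tensor is smooth, changes sign under each reflection, and vanishes at the
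vertex. So it is $O(r_1^2+r_2^2)$, and its components in $(x,z)$ are bounded.
Furthermore $\Theta_{xx}=0$ on the open edges, while on $r_1=0$
\begin{equation}\label{edge}
\Theta_{12}=-Be^{\nu}\,\partial_2\kappa .
\end{equation}

Let $\bar\rho(x)$ be the mean of $\rho$ over $z$. By \nn{vert} it is strictly
concave, and $\bar\rho'\to0$ at infinity, so $\bar\rho'>0$. Integrating the
$x$-component of \nn{bianchi} over the half-cylinder gives
$\lambda\int\chi\bar\rho'\,dx=0$. Hence $\lambda=0$. Now
$\Theta_{xx}-i\Theta_{xz}$ is a bounded holomorphic function which tends to zero
at infinity. Its real part vanishes on the boundary except at finitely many
points, so it is zero. Thus $g$ is Einstein. By \nn{edge}, $\kappa$ is constant on
$I_0$, and the normalisation and symmetry give $\kappa\equiv1$.

At a solution $\Theta$ and $e$ vanish and $\kappa$ is constant. Linearising, we
find that $\dot\Theta$ has all the properties just used, with $\dot\lambda$ and
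$\dot\kappa$ in place of $\lambda$ and $\kappa$. This proves (ii).
\end{proof}

\subsection{The geometry of a solution}

From now on either $\beta<1$ or $g=g_1$. We write $r$ for the distance to $Z$.

\begin{lemma}\label{geom}
Let $g$ be a solution with angle $\beta$.\\
(i) If $\beta<1$, then \nn{asym} holds.\\
(ii) The diameter of $M$ is at most $\pi$, and the Bishop--Gromov inequalities
hold for balls centred off $Z$.\\
(iii) If $u\neq0$ is an $H^1$ function on $\Sigma$ with period $\pi$ in $z$ and
$\int u\,d\mu=0$, then
\[
\int|\nd u|^2d\mu>4\int u^2d\mu .
\]
\end{lemma}

\begin{proof}
For $g_1$, parts (ii) and (iii) are the theorems of Myers, Bishop--Gromov and
Lichnerowicz--Obata. So let $\beta<1$.

(i) Suppose that $u$ is bounded, has period $\pi$, and satisfies
$\Delta_0u=O(e^{-cx})$ with $0<c<2$. Its non-zero frequencies are at least $2$,
so $u$ is a constant plus $O(e^{-cx})$. Apply this to $G$ and $n$, whose
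Laplacians are $O(|\nd G|^2)+O(e^{-2\beta x})$, and use interior estimates. The
decay rate doubles at each application until it reaches $2\beta$.

(ii) It suffices to show that a shortest path between points off $Z$ avoids $Z$,
for then the usual proofs apply. Suppose not, and follow the path at unit speed
up to its first contact with $Z$. Its momentum $p=g(\dot c,\partial/\partial\theta)$
is constant. By (i), the square of its horizontal speed is
$1-G^{-1}(p,p)=c_0+O(r^2)$ for a constant $c_0\geq0$. If $c_0=0$ then
$|\dot r|\leq Cr$, and $Z$ is not reached in finite time. If $c_0>0$, blow up at
the point of contact. We obtain a minimising line in the product of $\R^2$ with
the flat cone of angle $2\pi\beta$. Its projection to the cone is a non-constant
minimising line through the apex, which is impossible.

(iii) The metric is bi-Lipschitz to a smooth one. So the least Rayleigh quotient
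$\lambda_1>0$ is attained by an eigenfunction $u$, which is smooth on
$M\setminus Z$. In the coordinate $\zeta$ the factor $e^{2\nu}$ lies in $L^p$ for
some $p>1$, so $u$ is bounded near $o$. As in (i), $u-u(o)=O(e^{-2\beta x})$ with
derivatives. Hence $|\nd u|^2=O(e^{-2\beta x})$ with derivatives, and $Z$
contributes no boundary term to Bochner's formula. Therefore
\[
\lambda_1(\lambda_1-3)\int u^2d\mu=\int|\nd^2u|^2d\mu
\geq\tfrac14\lambda_1^2\int u^2d\mu ,
\]
where $\nd^2$ is the Hessian of $g$. So $\lambda_1\geq4$. If equality holds then
$\nd^2u=-ug$. It follows that $|\nd u|^2+u^2$ is constant, and the vertical trace
gives $\nd f\cdot\nd u=-2u$. Both gradients tend to zero at $Z$. So $u(o)=0$, the
constant is zero, and $u=0$. This is a contradiction.
\end{proof}

\subsection{The linearised operator}

\begin{lemma}\label{fred}
At a solution, $D\cF_\beta$ is a Fredholm operator of index zero.
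\end{lemma}

\begin{proof}
The unknown $\lambda$ and the last component of $\cF_\beta$ make opposite
contributions to the index. So it suffices to treat the linearisation $L$ of
$(-2bE_\T,-be)$ with respect to $(G,n)$. On $x\geq1$ this is $\Delta_0$ plus lower
order terms whose coefficients are $O(e^{-\delta x})$. Let $L_0$ be obtained by
cutting off those terms for large $x$. Let $w>0$ be a smooth even symmetric
function equal to $|\zeta|^2$ for large $x$. For any constant $c$ the difference
$L-(L_0-cw)$ is compact. We show that $L_0-cw$ is invertible for large $c$. It
commutes with $\cR$, so we may ignore the symmetry.

The operator $w^{-1}L_0$ has smooth coefficients at $o$, where it is the
Laplacian in $\zeta$. First let it act on the ordinary H\"older spaces of the
closed disc, with the same conditions as before in the corner charts. There, by
\nn{system}, it is a positive smooth even multiple of a triangular operator, plus
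first order terms with smooth coefficients. The diagonal entries of the
triangular operator are $\Delta_{(2)},\Delta_{(1)},\Delta_{(3)},\Delta_{(0)}$, and
the other entries are smooth even multiples of the $D_i$. In interior charts its
principal part is a multiple of the Laplacian.

Cover the disc by finitely many charts, and extend each principal part $P$ to the
whole plane, keeping its form. Measure H\"older norms after multiplying lengths
by $\sqrt c$. The diagonal entries of $c^{-1}P-1$ then have inverses
$C^{0,a}\to C^{2,a}$ bounded independently of $c\geq1$, by the maximum principle
and the Schauder estimates for the lifted operators. By successive substitution
the same holds for $c^{-1}P-1$ itself. Patch these inverses with a fixed even
partition of unity. The commutators and the lower order terms have norm
$O(c^{-1/2})$, so we obtain left and right inverses of $c^{-1}w^{-1}L_0-1$ up to
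errors of that size. Hence $w^{-1}L_0-c$ is invertible for large $c$.

Now return to the weighted spaces. A bounded solution of $(w^{-1}L_0-c)u=0$ is
smooth at $o$, and so vanishes. Given $F\in\cY^0\times\cX^0$, we have
$w^{-1}F=O(|\zeta|^{\delta-2})$. Convolution with the fundamental solution solves
$(w^{-1}L_0-c)u=w^{-1}F$ near $o$, with $u=u(o)+O(|\zeta|^\delta)$ since
$0<\delta<1$. Scaled Schauder estimates give the corresponding bounds for the
derivatives. After cutting off $u$, the remaining right-hand side vanishes near
$o$, and the previous paragraph applies to it.
\end{proof}

\begin{proposition}\label{nondeg}
(i) At a solution, $D\cF_\beta$ is an isomorphism.\\
(ii) Along a $C^1$ family of solutions parametrised by $\beta$,
\begin{equation}\label{schl}
\frac{d\cV}{d\beta}=\frac{2\pi}{3}\,\rho(o).
\end{equation}
\end{proposition}

\begin{proof}
Consider either an element of the kernel or the derivative of the family. By
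Lemma~\ref{zeros} and its proof, in both cases we have a smooth solution of the
linearisation of \nn{vert} and $e=0$, with $\dot\kappa\equiv0$. Put
\[
\phi=\dot f,\qquad\xi=\dot\Phi,\qquad\psi=\dot\nu-\phi/2 .
\]
Linearising $\Delta f=-6$ and $e=0$ gives
\begin{align}
&\Delta\phi+\nd f\cdot\nd\phi+6\phi+12\psi=0,\label{l1}\\
&2\Delta_h\dot\nu=\nd f\cdot\nd\phi-\langle d\Phi,\nd\xi\rangle .\label{l2}
\end{align}
The linearisation of $\tau(\Phi)=0$ says that the Jacobi operator of $\Phi$,
applied to $\xi$, equals $-d\Phi(\nd\phi)$. The target has negative curvature, so
\begin{equation}\label{l3}
\tfrac12\Delta|\xi|^2\geq|\nd\xi|^2-\langle d\Phi(\nd\phi),\xi\rangle .
\end{equation}

Define the one-form $\eta=2\psi\,df-\langle d\Phi,\xi\rangle$. In a corner chart
it differs by a smooth form from
\[
(2\psi-\dot v)\frac{dr_1}{r_1}+(2\psi+\dot v)\frac{dr_2}{r_2}.
\]
By \nn{kappa} and $\dot\kappa=0$, the two coefficients vanish on $r_1=0$ and
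$r_2=0$ respectively. So $\eta$ is bounded near $\cA$. The functions $\phi$,
$\psi$ and $|\xi|^2=\dot v^2+e^{2v}r_1^2r_2^2\dot\omega^2$ are smooth there. Hence
$\cA$ contributes no boundary terms below. By \nn{vert},
\[
\dv\eta=2\nd f\cdot\nd\psi-12\psi-\langle d\Phi,\nd\xi\rangle .
\]
So \nn{l2} can be written as
$2\Delta\psi+\Delta\phi=2\nd f\cdot\nd\phi+12\psi+\dv\eta$. With \nn{l1} this
gives
\begin{equation}\label{key}
3\Delta\phi+2\Delta\psi+12(\phi+\psi)=\dv\eta .
\end{equation}

For (ii), note that $\psi+x\in\cX^2$ on $x\geq1$, and that
$\eta=O(xe^{-\delta x})$ in the coordinates $(x,z)$. Integrating \nn{key} gives
$12\int(\phi+\psi)\,d\mu=4\pi\rho(o)$. The variation of $d\mu$ is
$2(\phi+\psi)\,d\mu$, and \nn{schl} follows.

For (i), both $\phi$ and $\psi$ lie in $\cX^2$, so $Z$ contributes no boundary
terms either. Integrating \nn{key} shows that if $\phi$ has mean $m$, then $\psi$
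has mean $-m$. Next multiply \nn{key} by $\phi$ and integrate. By \nn{l1},
\[
\int\phi\dv\eta\,d\mu=\int\Big(2\psi(\Delta\phi+6\phi+12\psi)
+\langle d\Phi(\nd\phi),\xi\rangle\Big)d\mu .
\]
The terms $2\psi\Delta\phi$ and $12\phi\psi$ cancel, and we are left with
\[
\int\Big(3|\nd\phi|^2-12\phi^2+24\psi^2
+\langle d\Phi(\nd\phi),\xi\rangle\Big)d\mu=0 .
\]
Now use the integral of \nn{l3} and the inequality $\int\psi^2d\mu\geq m^2\cV$.
The result is
\[
3\int\big(|\nd\phi|^2-4(\phi-m)^2\big)d\mu+12\int\psi^2d\mu
+\int|\nd\xi|^2d\mu\leq0 .
\]
By Lemma~\ref{geom}(iii), $\phi=m$, $\psi=0$ and $\nd\xi=0$. Then $m=0$. Also
$\xi(o)$ is fixed by a non-trivial rotation, so $\xi=0$. Thus the kernel is
trivial, and Lemma~\ref{fred} completes the proof.
\end{proof}

\section{Decreasing the cone angle}\label{closing}

In this section solutions have angle $\beta\in[\beta_0,1)$, and constants may
depend on $\beta_0$. Let $\ell$ be the hyperbolic distance from $\Phi$ to
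$\Phi_o$. Since $\Phi$ is harmonic,
\begin{equation}\label{conv}
\Delta\ell^2\geq2|d\Phi|^2 .
\end{equation}
By symmetry $\ell(o)=0$. So on any disc $x\geq X>0$ the function $\ell$ attains
its maximum on the boundary.

\begin{lemma}\label{int}
Suppose that $\ell\leq D$ on the disc $x\geq X$. Use $\zeta_X=e^X\zeta$ as a
coordinate there, with area element $dA$, and write
\[
d\mu=e^q|\zeta_X|^{2\beta-2}dA .
\]
Let $t<1$.\\
(i) The integral of $(|\nd f|^2+|d\Phi|^2)\,dA_h$ over a coordinate disc of
radius $\epsilon$ centred in $|\zeta_X|\leq t$ tends to zero with $\epsilon$, at a
rate depending only on $D$ and $t$.\\
(ii) For every $p<\infty$ we have
$\|e^q\|_{L^p(|\zeta_X|\leq t)}\leq C(D,p,t)\,\cV$.
\end{lemma}

\begin{proof}
The function $q$ differs by a constant from $2\nu+2\beta x+f$, where $\nu$ refers
to the coordinates $(x,z)$. It is bounded near $o$. By \nn{vert} and $e=0$, the
measure $-\Delta_hq\,dA_h$ equals
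\[
\mathfrak m=\big(\tfrac12|\nd f|^2+\tfrac12|d\Phi|^2+6\big)dA_h ,
\]
and it has no atom at $o$. Let $u$ be a Lipschitz function with compact support
in the disc. Multiplying $\Delta_hf+|\nd f|^2+6=0$ by $u^2$ gives
\[
\int u^2\big(\tfrac12|\nd f|^2+6\big)dA_h\leq2\int|\nd u|^2dA_h .
\]
Multiplying \nn{conv} by $u^2$ gives
\[
\int u^2|d\Phi|^2dA_h\leq D\int\big(2|u||\nd u|+u^2|\nd f|\big)|d\Phi|\,dA_h .
\]
Hence $\int u^2\mathfrak m\leq C(D)\int|\nd u|^2dA_h$. The last integral is
conformally invariant, so a logarithmic cut-off proves (i), and indeed the same
statement for $\mathfrak m$.

Choose $\epsilon$ so that these discs have $\mathfrak m$-measure at most $1/p$.
On one of them write $q=q_1+q_2$, where $q_1\geq0$ is the Dirichlet potential of
$\mathfrak m$ and $q_2$ is harmonic. By \cite[Theorem 1]{BMe}, the integral of
$\exp(2\pi q_1/\|\mathfrak m\|)$ is bounded by a constant times $\epsilon^2$. So
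$\int e^{pq_1}dA\leq C$. On the concentric disc of half the radius, the mean value
inequality gives
\[
e^{q_2}\leq C\int e^{q_2}dA\leq C\int e^qdA\leq C\cV .
\]
A finite covering proves (ii).
\end{proof}

\subsection{The volume bound}

The next estimate does not assume any non-collapsing.

\begin{proposition}\label{vol}
Every solution satisfies $\rho(o)\leq C\cV$.
\end{proposition}

\begin{proof}
The function $u=\log(\rho\cosh\ell)$ is the logarithm of
$\frac12\tr(\Phi_o^{-1}G)$. So it is smooth on $M\setminus Z$, except for
logarithmic singularities at the fixed points of $\T$. Its gradient has no flux
through $Z$ or through those points. Thus $\int\Delta u\,d\mu=0$, that is,
\[
\int\Delta\log\cosh\ell\ d\mu=6\cV .
\]
In polar coordinates $(\ell,\vartheta)$ about $\Phi_o$, the Hessian of
$\log\cosh\ell$ is $\cosh^{-2}\ell\,d\ell^2+\sinh^2\ell\,d\vartheta^2$. This
dominates $|d\cK|^2$, where $\cK=e^{i\vartheta}\tanh\ell$. Since $\Phi$ is
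harmonic, we obtain
\begin{equation}\label{klein}
\int\rho\,\big(|\cK_x|^2+|\cK_z|^2\big)\,dx\,dz\leq6\cV .
\end{equation}

The mean $\bar\rho$ vanishes at $0$, is concave, and satisfies
$0<\bar\rho'\leq3\cV/\pi<\cV$. Let $m$ be a large absolute constant. If
$\rho(o)\leq m\cV$ there is nothing to prove. Otherwise choose $X$ with
$\bar\rho(X)=m\cV$. On the disc $x\geq X$ the superharmonic function $\rho$
dominates the harmonic extension of its boundary values. By Harnack's inequality
$\rho\geq cm\cV$ for $x\geq X+1$, where $c>0$ is absolute. So if $m$ is large,
\nn{klein} provides $x_0\in[X+1,X+2]$ with
$\int|\cK_z(x_0,z)|\,dz\leq\frac12$.

Translation of $z$ by $2\pi/N$ rotates $\cK$ through $\pi$ or $\pm2\pi/3$. Hence
\[
|\cK(x_0,z)|\leq|\cK(x_0,z+2\pi/N)-\cK(x_0,z)|\leq\tfrac12 .
\]
Therefore $\ell\leq1$ on $x\geq x_0$, and Lemma~\ref{int} applies on this disc.
Integrating the equation for $\bar\rho$ twice gives
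\[
\rho(o)=\bar\rho(x_0+1)+\frac3\pi\int_{x>x_0+1}(x-x_0-1)\,d\mu .
\]
The first term is at most $(m+3)\cV$. The second is at most $C\cV$ by
Lemma~\ref{int}(ii) and H\"older's inequality, because
$|\zeta|^{2\beta_0-2}\log|\zeta|$ lies in $L^{p}$ for some $p>1$.
\end{proof}

\subsection{Compactness}

\begin{proposition}\label{cpt}
Any sequence of solutions with angles in $[\beta_0,1)$ and $\cV\geq v_0>0$ has a
subsequence that converges in $\cY^2\times\cX^2$ to a solution.
\end{proposition}

\begin{proof}
Constants may now depend on $v_0$. We mostly omit the index $i$ of the sequence.
By Lemma~\ref{geom}(ii),
\begin{equation}\label{noncol}
ct^4\leq\Vol B(p,t)\leq Ct^4\qquad(p\notin Z,\ t\leq\pi).
\end{equation}
Let $d$ be the distance from $Z$ to $\cA$.

\medskip\noindent
{\bf Step 1:} {\em We have $d\geq c$.} Take a shortest path in $\Sigma$ from $o$
to the boundary. Its $N$ rotated images meet only at $o$, since a common point
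would have the same parameter on both paths and so be fixed by a rotation. They
cut $\Sigma$ into $N$ congruent sectors. The circle generated by any $V_j$ has a
fixed point at distance $d$ from any given point of $Z$, so it moves that point
by at most $2d$. Two such circles generate $\T$, so $Z$ has diameter at most $4d$
in $M$. By \nn{noncol}, the set $r\leq2d$ has volume at most $Cd^4$.

Let $u$ equal $\min\{1,(r/d-1)_+\}$ on one pair of opposite sectors, the negative
of this on another such pair, and zero elsewhere. It has period $\pi$ and mean
zero. Its Dirichlet integral is at most $Cd^2$, while
$\int u^2d\mu\geq\frac4N\cV-Cd^4$. Lemma~\ref{geom}(iii) gives $\cV\leq Cd^2$, as
required.

\medskip\noindent
{\bf Step 2:} {\em The curvature is uniformly bounded where $r\geq2d/3$.} Suppose
that the maximum of $(r-d/2)_+^2|\Rm|$ tends to infinity. Rescale so that
$|\Rm|=1$ at a maximum point $q_i$. Balls about $q_i$ with radii tending to
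infinity then miss $Z$ and have bounded curvature. By \nn{noncol}, a subsequence
converges smoothly to a complete, non-flat, Ricci-flat four-manifold $X$ with
Euclidean volume growth. Such a manifold is asymptotically locally Euclidean
\cite[Section 8]{CN}, \cite{BKN}. That is, it has one end, asymptotic to
$\R^4/\Gamma$ for a finite group $\Gamma$ acting freely on $S^3$. The rigidity
case of the Bishop--Gromov inequality shows that $\Gamma\neq1$.

The curvature of $X$ tends to zero at infinity, whereas $|\Rm|=1$ on the connected
orbit $\T q_i$. So these orbits have bounded diameter. Hence any sequence of
elements of $\T$ subconverges to an isometry of $X$ which moves the base point a
bounded distance. Such isometries preserve the radial function $t$ of the end and
its gradient, up to errors that are uniformly $o(t)$ and $o(1)$. This is seen by
blowing down to the cone. Transplant $t$ to $M$ and average it over $\T$. For each
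large $L$, and then all large $i$, the level set $Y_L$ of the average at height
$L$ is a radial graph. Thus $Y_L$ is an invariant hypersurface diffeomorphic to
$S^3/\Gamma$. It bounds an invariant region $\Omega_L\subset B(q_i,2L)$.

The image of $Y_L$ in $\Sigma$ is either an interior closed curve or an arc whose
ends lie on open edges. A closed curve gives a three-torus. An arc gives
$S^1\times S^2$ if its ends lie on the same edge, and $S^3$ if they lie on
adjacent edges. None of these is $S^3/\Gamma$. It follows that $Y_L$ meets $\cA$
and that $\Omega_L$ contains one of the $N$ spheres of $\cA$ entirely.

Fix such an $L$. The spheres are congruent under $\cR$ and their union is
connected, so $\cA\subset B(q_i,(4N+2)L)$. But $Y_{L'}$ meets $\cA$ for every large
$L'$, once $i$ is large. This is a contradiction.

\medskip\noindent
{\bf Step 3:} {\em For some $x_1>0$, the functions $s,v,\omega,\nu$ are bounded in
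every $C^j$ on $x\leq x_1$.} By Steps 1 and 2, \nn{noncol} and the Einstein
equation, a tube of fixed radius about $\cA$ has uniformly bounded geometry of
all orders. It is connected and has bounded volume, so its intrinsic diameter is
bounded. At a fixed point of $\T$ the fields $V_j$ vanish and their derivatives
are standard rotations. The equation $\nd^2V=\Rm*V$ then bounds these Killing
fields, with all their derivatives, on the tube.

So a subsequence of the tubes converges smoothly, together with the actions of
$\T$ and the involution $\theta\mapsto-\theta$. Isometric actions are linear in
normal coordinates at a fixed point. Also a subgroup that fixes a point of the
limit has very small orbits in the approximating manifolds, and fixes their
centres of mass. Hence the isotropy groups persist in the limit and no new ones
appear. Passing to the fixed surface of the involution, we see that collars of
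$\partial\Sigma$ converge smoothly as Riemannian surfaces with $N$ geodesic edges
and right-angled corners. The matrices $G$ also converge. Their limit is positive
definite off the boundary and has the non-degenerate form \nn{corner} along it.

It remains to compare this convergence with our fixed coordinates. On each collar
$x$ is a positive harmonic function which vanishes on $\partial\Sigma$ and has
total flux $2\pi$ there. By the boundary Harnack inequality and odd reflection, a
subsequence converges smoothly to a function with the same properties. The limit
has non-zero gradient along the edges. Being positive in a quadrant, it vanishes
to order exactly two at the vertices. Thus the conjugate functions $z$ and the
corner charts converge smoothly to charts on the limit, near its boundary. By the
minimum principle, $x$ has a uniform positive lower bound outside any fixed
collar. The claim follows.

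\medskip\noindent
{\bf Step 4:} {\em Estimates on the remaining disc.} On $x\geq x_1/2$ the maximum
principle and Step 3 give $\ell\leq C$ and $\rho\geq c$. Define $p\in(1,2)$ by
$2-2/p=3\beta_0/2$. Then $|\zeta|^{2\beta_0-2}\in L^{p'}$ for some $p'>p$. By
Lemma~\ref{int}(ii), the density of $d\mu$ in the coordinate $\zeta$ is bounded in
$L^p$ on $x\geq2x_1/3$. So \nn{vert} bounds $\rho$ in $W^{2,p}$, and hence
uniformly. It follows that $G$ and $G^{-1}$ are bounded, and that $e^{2\nu}$ is
bounded in $L^p$.

In the coordinate $\zeta$, the equation $E_\T=0$ bounds the Euclidean Laplacian of
$G$ by $C|\nd G|^2+Ce^{2\nu}$. By \nn{asym}, each $G$ lies in $W^{2,p}$. Let $u$
be a cut-off function on a disc $B_\epsilon$ and put $p^*=2p/(2-p)$. The elliptic
estimate and H\"older's inequality give, as in \cite{SU},
\[
\|uG\|_{W^{2,p}}\leq C\|\nd G\|_{L^2(B_\epsilon)}\|\nd(uG)\|_{L^{p^*}}
+C_\epsilon ,
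\]
with $C$ independent of $\epsilon$. By Lemma~\ref{int}(i) and the Sobolev
inequality, the first term on the right can be absorbed for a uniform $\epsilon$.
Thus $G$ is bounded in $W^{2,p}$ on $x\geq3x_1/4$. Since $p^*>2p$, the equation
$e=0$ and Step 3 then bound $n$ in $W^{2,p}$ as well.

By scaling, $G-G(o)$ and $n-n(o)$ have $W^{2,p}$ norm $O(e^{-3\beta_0x/2})$ on unit
pieces of the cylinder. As $p^*>2$, interior estimates for the semilinear system
improve this to the same uniform bound in $C^3$. Since $3\beta_0/2>\delta$, this
and Step 3 give precompactness in $\cY^2\times\cX^2$. The bounds also show that
any limit is admissible. It is a solution by Lemma~\ref{zeros}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cone}]
Fix $\beta_0\in(0,\frac12)$. By Proposition~\ref{nondeg}(i), the implicit function
theorem and Lemma~\ref{zeros}, any solution with $\beta_0<\beta<1$, and also
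$g_1$, lies in a locally unique smooth family of solutions parametrised by the
angle. Let $(\beta_*,1]$, with $\beta_*\geq\beta_0$, be the largest interval over
which the family through $g_1$ continues.

By \nn{schl} and Proposition~\ref{vol}, we have $d\cV/d\beta\leq C\cV$ along the
family. Hence $\cV(\beta)\geq e^{-C}\cV(1)$ on the whole interval. Suppose that
$\beta_*>\beta_0$. By Proposition~\ref{cpt}, a sequence of members of the family
converges to a solution with angle $\beta_*$. By local uniqueness, the family
through that solution continues ours beyond $\beta_*$. This is a contradiction,
so $\beta_*=\beta_0$. As $\beta_0$ was arbitrary, there is a solution for every
angle in $(0,1)$. Lemma~\ref{geom}(i) gives \nn{asym}.
\end{proof}

\subsection{Examples}

The first manifolds in Theorem~\ref{main} beyond the classical ones occur at
$\beta=2/3$. They are $(S^2\times S^2)\#(S^2\times S^2)$ and $5\CP\#2\bCP$. Taking
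products of the $M_k$ with round spheres gives positive Einstein manifolds with
unbounded second Betti number in dimension six and all higher dimensions.

For $N=4$, reversing one of the two angles sends solutions to solutions and fixes
$g_1$. By local uniqueness it fixes the whole family, so $G$ is diagonal. The
metric on $M_k$ then has the form $\bar g+u^2(d\theta^2)^2$, where $\bar g$ is a
metric on $S^3$ with $k$ balls removed and $u$ vanishes on the boundary. Thus
$-u^2dt^2+\bar g$ is a static vacuum space-time with positive cosmological
constant and $k$ congruent spherical horizons.

The symmetry $\cR$ was used in an essential way. It fixes the conformal type of
the orbit polygon and makes the values of $\kappa$ on the different edges agree.
Without it these become $N-1$ genuine conditions, and the argument above does not
decide which other four-manifolds with a $\T$-action carry positive Einstein
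metrics.

\end{document}
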